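\documentclass[10pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathrsfs}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\GG}{\mathbf{G}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\so}{\mathscr{O}}
\newcommand{\se}{\mathscr{E}}
\newcommand{\sa}{\mathscr{A}}
\newcommand{\scc}{\mathscr{C}}
\newcommand{\si}{\mathscr{I}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\eet}{\textrm{\rm\'et}}
\newcommand{\wt}{\widetilde}
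\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\ind}{ind}

\begin{document}

\title[Brauer classes without Azumaya algebras]{Brauer classes without Azumaya algebras on smooth proper rigid analytic varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Grothendieck asked whether every torsion class in $H^2_{\eet}(X,\Gm)$ comes from an Azumaya algebra. We show that the answer is negative for smooth proper rigid analytic varieties over $\mathbf{C}_p$, for every $p$ and in every dimension at least $6$. The examples are quotients of a period domain for $\Sp_4$ by arithmetic lattices. They also show that, in a fixed dimension, the index of a Brauer class is not bounded in terms of its period, and that the resolution property fails.
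\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The aim of this paper is to show that Gabber's theorem on the Brauer groups of projective varieties does not extend to smooth proper rigid analytic varieties. We construct such varieties carrying torsion Brauer classes that are not represented by any Azumaya algebra, even after an arbitrary extension of the ground field.

Let $K$ be a finite extension of $\Q_p$ and let $\mu(K)$ be its group of roots of unity. Let $C$ be any complete algebraically closed extension of $K$, for example $\mathbf{C}_p$.

\subsection{Definitions}
A scheme or an analytic space $X$ has two Brauer groups:
\[
\Br(X)\ \subset\ \Br'(X):=H^2_{\eet}(X,\Gm)_{\rm tors}.
\]
The smaller one consists of the classes of Azumaya algebras, i.e., of sheaves of algebras that are \'etale locally matrix algebras over $\so_X$. The question whether the two groups agree goes back to Grothendieck \cite{Gro}. Gabber proved that they do for quasi-compact separated schemes with an ample line bundle (see \cite{dJ}), and a non-separated counterexample was given in \cite{EHKV}. Equality also holds for several classes of compact complex manifolds that need not be algebraic:
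\begin{enumerate}
\item for tori, by Elencwajg--Narasimhan \cite{EN};
\item for K3 surfaces, by Huybrechts--Schr\"oer \cite{HS}, and for many other surfaces and manifolds, by Schr\"oer \cite{Sch}.
\end{enumerate}
To our knowledge, the question for smooth proper rigid analytic varieties had not been answered.

There is a quantitative version of the question. Let $X$ be connected and let $\alpha\in\Br(X)$. The \emph{period} $\per(\alpha)$ is the order of $\alpha$. The \emph{index} $\ind(\alpha)$ is the greatest common divisor of the degrees of the Azumaya algebras representing $\alpha$, where an algebra of rank $r^2$ has degree $r$. The period--index problem asks for a bound on the index in terms of the period and of $\dim X$ (see \cite{CT}).

The classes we use come from the topology of $X$. Suppose that $X=\Gamma\backslash\Omega$, for a discrete group $\Gamma$ acting freely and properly on a space $\Omega$ over $K$. Let
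\begin{equation}\label{ext}
1\to\mu\to\wt\Gamma\to\Gamma\to1
\end{equation}
be a central extension by a finite cyclic group, and let $\chi:\mu\to C^\times$ be a character. We write $\alpha_\chi\in\Br'(X_C)$ for the image of the class of \eqref{ext} under
\[
H^2(\Gamma,\mu)\to H^2_{\eet}(X_C,\mu)\xrightarrow{\ \chi\ }H^2_{\eet}(X_C,\Gm).
\]
If $\chi$ takes values in $K^\times$, this class is defined on $X$. A \emph{$\chi$-representation} is a nonzero finite-dimensional representation of $\wt\Gamma$ over $C$ on which $\mu$ acts through $\chi$.

\subsection{Main results}
Let $G=\Sp_4$. It acts on $Y=\PP^3\times Q$, where the quadric threefold $Q$ is the variety of Lagrangian planes. Our geometric results are collected in the following theorem.

\begin{theorem}\label{main1}
There is a $G(K)$-stable open subspace $\Omega\subset Y^{\an}$ such that, for every torsion-free cocompact lattice $\Gamma\subset G(K)$, the following holds.
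\begin{enumerate}
\item The group $\Gamma$ acts freely and properly on $\Omega$, and $X=\Gamma\backslash\Omega$ is a smooth, proper, geometrically connected rigid analytic variety of dimension $6$ over $K$.
\item {\rm (Representability)} For an extension \eqref{ext} and a character $\chi$, the class $\alpha_\chi$ lies in $\Br(X_C)$ if and only if there exists a $\chi$-representation.
\item {\rm (Index)} In that case, let $D$ be the greatest common divisor of the dimensions of the $\chi$-representations. Then
\[
\ind(\alpha_\chi)\mid D\quad\text{and}\quad D\mid 8640\cdot\ind(\alpha_\chi).
\]
\item {\rm (Ideal sheaves)} There is a point $x\in X(C)$ whose ideal sheaf $\si_x$ satisfies $\Hom(E,\si_x)=0$ for every vector bundle $E$ on $X_C$.
\end{enumerate}
\end{theorem}

The main point is the ``only if'' part of (2). An Azumaya algebra gives a twisted vector bundle, which has no reason to be flat, and we have to extract a representation from it. We choose $\Omega$ so that its complement is a compact family of subvarieties of codimension at least $3$. Then $\Omega_C$ contains many projective surfaces that are complete intersections in $Y_C$. Along each of them a vector bundle on $\Omega_C$ is formally algebraic, by Grothendieck's Lefschetz theorems. It follows that its space of formal sections along a complete intersection curve is finite-dimensional and is canonically independent of the curve. The group $\wt\Gamma$ acts on this space. We never need the formal sections to converge.

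For arithmetic lattices, the congruence subgroup property tells us enough about $\chi$-representations to answer the questions above.

\begin{corollary}\label{main2}
Let $d\geq6$. In each of the following statements, $X$ is a smooth, proper, geometrically connected rigid analytic variety of dimension $d$ over $K$.
\begin{enumerate}
\item {\rm (Grothendieck's question)} Let $N=|\mu(K)|$. There exist $X$ and $\alpha\in\Br'(X)$, killed by $N$, such that $m\alpha_C\in\Br(X_C)$ only if $N\mid 2m$. In particular, if $N>2$, then
\[
\Br(X)\neq\Br'(X)\quad\text{and}\quad\Br(X_C)\neq\Br'(X_C).
\]
\item {\rm (Period and index)} For every prime $\ell$ and every $n$, there exist $X$ and $\beta\in\Br(X_C)$ with $\per(\beta)=\ell$ and $\ind(\beta)\geq\ell^n$.
\item {\rm (Resolution property)} There exist $X$ and a coherent sheaf on $X_C$ that is not a quotient of a vector bundle.
\end{enumerate}
\end{corollary}

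Since $K$ is arbitrary, it follows that for every $p$ every finite cyclic group embeds into $\Br'(X)/\Br(X)$ for some smooth proper sixfold $X$ over $\mathbf{C}_p$ (see Example \ref{examples}).

\begin{remark}
\begin{enumerate}
\item Domains of points that are stable for all maximal split tori, and their quotients by lattices, were introduced by van der Put and Voskuil \cite{PV}; see also \cite{DOR}. Our $\Omega$ is their construction applied to a product of two flag varieties. We prove the properties that we need. Complex manifolds covered by domains with a small complement were studied by L\'arusson \cite{Lar}.
\item Schr\"oer \cite{Sch} obtains Azumaya algebras from the assumption that the fundamental group is good in the sense of Serre. We use the failure of goodness discovered by Deligne \cite{Del}. Proposition \ref{deligne} is his argument. For cocompact $p$-adic symplectic lattices it was used in \cite{DGLT}, for a different purpose.
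\item For complex tori, Voisin \cite{Voi} showed that the resolution property can fail, and Hotchkiss \cite{Hot} showed that the bound $\ind\mid\per^{d-1}$ can fail. On tori the index is still bounded in terms of the period and the dimension, in contrast with Corollary \ref{main2}(2).
\item We prove nothing in dimension at most $5$, or for varieties with good or projective reduction.
\end{enumerate}
\end{remark}

\subsubsection*{Notation and conventions}
We write $\so_K$ for the ring of integers of $K$ and $\varpi$ for a uniformizer, and we set $q=|\varpi|^{-1}>1$. Words such as ``open'' and ``compact'', applied to an analytic space, refer to its Berkovich space \cite{Ber}. A separated strictly analytic space is proper as a rigid space if and only if it is compact and has no boundary \cite{Tem}. For the \'etale topology, and for \'etale descent of vector bundles, we refer to \cite{dJP}.

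\section{A period domain and its quotients}

In this section we construct $\Omega$ and show that $G(K)$ acts on it properly and cocompactly.

\subsection{Stability for the diagonal torus}
Let $W=K^4$, with a symplectic basis $e_1,e_2,e_{-2},e_{-1}$, and let $G=\Sp(W)$, with the $\so_K$-structure given by this basis. The diagonal torus $T$ acts on $e_{\pm i}$ with weight $\pm\varepsilon_i$. We identify its cocharacter lattice with $\Z^2$.

Let $\PP^3$ be the variety of lines in $W$, let $Q\subset\PP(\wedge^2W)$ be the variety of Lagrangian planes, and let $Y=\PP^3\times Q$. We use the equivariant closed embedding
\[
Y\hookrightarrow\PP(P),\quad P=W^{\otimes3}\otimes(\wedge^2W)^{\otimes2},\quad y=([v],[w])\mapsto[\hat y],\quad \hat y=v^{\otimes3}\otimes w^{\otimes2},
\]
and write $\so(1)$ for the resulting $G$-linearized line bundle. The degree of $Y$ is
\begin{equation}\label{degree}
\deg Y=\binom63\cdot3^3\cdot2^3\cdot\deg Q=8640.
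\end{equation}
For a point $y$ of $Y$ with values in a field, let $\hat y=\sum_\lambda\hat y_\lambda$ be the decomposition into $T$-weight vectors. For $\tau\in\R^2$, we set
\[
h_y(\tau):=\max\{\langle\lambda,\tau\rangle\ |\ \hat y_\lambda\neq0\}.
\]

\begin{lemma}\label{stability}
There is a closed subvariety $Z\subset Y$ of dimension at most $3$ such that:
\begin{enumerate}
\item if $y\notin Z$, then $h_y(\tau)>0$ for all $\tau\neq0$;
\item if $y\in Z$, then $h_y(\tau)<0$ for some $\tau\in\Z^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The walls of the Weyl chambers are spanned by the eight vectors $(\pm1,0)$, $(0,\pm1)$, $(\pm1,\pm1)$. Let $Z$ be the locus where $h_y$ is negative on one of them. It is closed and satisfies (2). It suffices to show that $h_y$ is linear on each chamber, that it never vanishes on these vectors, and that it is positive on them outside a subset of codimension $3$. By the symmetry under the Weyl group, we may restrict to the chamber $\tau_1\geq\tau_2\geq0$, which is spanned by $(1,0)$ and $(1,1)$.

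We have $h_y=3h_v+2h_w$, with the evident notation. On our chamber the weights of $W$, and those of $\wedge^2W$, are totally ordered. Hence $h_v$ and $h_w$ are linear there. The function $h_v$ equals
\[
\tau_1,\quad\tau_2,\quad-\tau_2,\quad-\tau_1
\]
on loci of codimension $i=0,1,2,3$ in $\PP^3$, respectively. The Pl\"ucker coordinates of weight zero of a Lagrangian plane are $x_0:=x_{1,-1}=-x_{2,-2}$, and the equation of $Q$ is
\[
x_0^2=x_{1,2}\,x_{-2,-1}-x_{1,-2}\,x_{2,-1}.
\]
So $x_{1,2}=x_{1,-2}=0$ forces $x_0=0$, and $h_w$ equals
\[
\tau_1+\tau_2,\quad\tau_1-\tau_2,\quad-\tau_1+\tau_2,\quad-\tau_1-\tau_2
\]
on loci of codimension $j=0,1,2,3$ in $Q$, respectively. On the stratum $(i,j)$ of $Y$, which has codimension $i+j$, we get the following values (rows are indexed by $i$ and columns by $j$):
\[
h_y(1,0):\ \begin{pmatrix}5&5&1&1\\2&2&-2&-2\\2&2&-2&-2\\-1&-1&-5&-5\end{pmatrix},
\qquad
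h_y(1,1):\ \begin{pmatrix}7&3&3&-1\\7&3&3&-1\\1&-3&-3&-7\\1&-3&-3&-7\end{pmatrix}.
\]
No entry is zero, and the entries with $i+j\leq2$ are positive.
\end{proof}

\subsection{The domain}
The group $G(K)$ acts continuously on the compact space $Y^{\an}$, and $G(\so_K)$ is compact. Hence the following subset of $Y^{\an}$ is open.

\begin{definition}
We set $\Omega:=Y^{\an}\setminus\bigcup_{k\in G(\so_K)}kZ^{\an}$.
\end{definition}

\begin{proposition}\label{action}
The space $\Omega$ is stable under $G(K)$. Moreover:
\begin{enumerate}
\item for every compact $B\subset\Omega$, the set $\{g\in G(K)\ |\ gB\cap B\neq\emptyset\}$ is bounded;
\item there is a compact $B_0\subset\Omega$ with $G(K)B_0=\Omega$.
\end{enumerate}
\end{proposition}

\begin{proof}
We equip $P$ and its scalar extensions with the maximum norm in the standard basis. This norm is $G(\so_K)$-invariant. The function
\[
f:G(K)\times Y^{\an}\to\R_{>0},\qquad f(g,y):=\|g\hat y\|/\|\hat y\|,
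\]
is continuous and satisfies $f(gg',y)=f(g,g'y)f(g',y)$. By the Cartan decomposition we can write $g=k'\tau(\varpi^{-1})k$, with $k,k'\in G(\so_K)$ and $\tau\in\Z^2$. Then
\begin{equation}\label{cartan}
f(g,y)=\max_\lambda\ q^{\langle\lambda,\tau\rangle}\,\|(k\hat y)_\lambda\|/\|\hat y\|.
\end{equation}

Let $B\subset\Omega$ be compact. The compact set $G(\so_K)B$ does not meet $Z^{\an}$. By Lemma \ref{stability}(1), for each point $y$ of this set, $0$ is an interior point of the convex hull of the weights of $\hat y$. By compactness there is a $c>0$ such that this remains true, for all such $y$, if we keep only the weights $\lambda$ with $\|\hat y_\lambda\|\geq c\|\hat y\|$. There are finitely many sets of weights, so \eqref{cartan} gives an $\epsilon>0$ with
\begin{equation}\label{growth}
f(g,y)\geq c\,q^{\epsilon|\tau|}\qquad\text{for all } y\in B,\ g\in G(K).
\end{equation}
On the other hand, if $y\notin\Omega$, then $\inf_gf(g,y)=0$, by \eqref{cartan} and Lemma \ref{stability}(2). Therefore
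\begin{equation}\label{intrinsic}
\Omega=\{y\in Y^{\an}\ |\ \textstyle\inf_gf(g,y)>0\},
\end{equation}
and this set is stable under $G(K)$.

If both $y$ and $gy$ lie in $B$, then $1=f(g^{-1},gy)f(g,y)\geq c^2q^{\epsilon|\tau|}$. So $\tau$ is bounded, which proves (1).

For (2), let $B_0$ be the set of $y\in Y^{\an}$ such that $f(g,y)\geq1$ for all $g$. It is closed, hence compact, and it lies in $\Omega$ by \eqref{intrinsic}. For $y\in\Omega$, the function $f(-,y)$ attains its minimum at some $g_0$, by \eqref{growth}. Then $g_0y\in B_0$.
\end{proof}

\subsection{Quotients}

\begin{corollary}\label{quotient}
A torsion-free cocompact lattice $\Gamma\subset G(K)$ acts freely and properly on $\Omega$, and $X=\Gamma\backslash\Omega$ is a smooth proper rigid analytic variety over $K$.
\end{corollary}

\begin{proof}
By Proposition \ref{action}(1), $\Gamma$ acts properly discontinuously on the locally compact Hausdorff space $\Omega$. The stabilizers are finite, hence trivial. So $X$ is a Hausdorff analytic space, and $\Omega\to X$ is a topological covering and a local isomorphism. In particular $X$ is smooth and has no boundary. It is separated, since the graphs of the elements of $\Gamma$ form a locally finite family of disjoint closed subspaces of $\Omega\times\Omega$. It is compact by Proposition \ref{action}(2), since $\Gamma\backslash G(K)$ is compact.
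\end{proof}

\section{Vector bundles on the period domain}

We now attach a finite-dimensional vector space to every vector bundle on $\Omega_C$, and use it to prove Theorem \ref{main1}. Throughout this section we work over $C$. Note that $\Omega_C$ is the complement in $Y_C^{\an}$ of the union of the $kZ_C^{\an}$, $k\in G(\so_K)$.

\subsection{Complete intersections}
A \emph{complete intersection} of dimension $e$ is a closed subscheme of $Y_C$, of dimension $e$, cut out by $6-e$ hypersurfaces of $\PP(P)_C$. It may be reducible or non-reduced. We say that a Zariski closed subset $S\subset Y_C$ \emph{lies in $\Omega$} if $S^{\an}\subset\Omega_C$ or, equivalently, if $S$ meets none of the $kZ_C$.

\subsubsection{Existence}

\begin{lemma}\label{ci}
Let $e\in\{1,2\}$, and let $S\subset Y_C$ be a closed subset of dimension at most $e$ that lies in $\Omega$. Then $S$ is contained in the support of a complete intersection of dimension $e$ that lies in $\Omega$.
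\end{lemma}

\begin{proof}
Choose a degree in which the forms vanishing on $S$ have no other common zeros. Let $\mathbb{A}$ be the affine space of $(6-e)$-tuples of such forms, and fix linear coordinates on it. For $a\in\mathbb{A}(C)$, let $Y_a\subset Y_C$ be the zero scheme of $a$. For general $a$, the scheme $Y_a\setminus S$ has dimension at most $e$. So there is a nonzero polynomial $\Phi_0$ on $\mathbb{A}$ such that $Y_a$ is a complete intersection whenever $\Phi_0(a)\neq0$. We scale $\Phi_0$ to have Gauss norm $1$.

The set
\[
I:=\{(g,a)\in G_C\times\mathbb{A}\ |\ Y_a\cap gZ_C\neq\emptyset\}
\]
is Zariski closed, because $Z$ is projective. Let $k\in G(\so_K)$. Our forms have no base point on $kZ_C$, and $\dim Z\leq3<6-e$. Hence $I$ does not contain $\{k\}\times\mathbb{A}$. As $G_C\times\mathbb{A}$ is affine, there is a regular function $\Phi$ vanishing on $I$ such that the polynomial $\Phi(k,-)$ has Gauss norm $1$. For all $k'$ in a neighborhood of $k$ in $G(\so_K)$, the polynomial $\Phi(k',-)$ has Gauss norm $1$ and has the same reduction as $\Phi(k,-)$.

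Finitely many such neighborhoods cover $G(\so_K)$. Together with $\Phi_0$, they give finitely many nonzero polynomials over the residue field of $C$, which is infinite. Choose $a$ with integral coordinates whose reduction is a zero of none of them. Then $Y_a$ is a complete intersection, it contains $S$, and it meets no $kZ_C$.
\end{proof}

\begin{corollary}\label{connected}
The space $\Omega_C$ is nonempty and connected.
\end{corollary}

\begin{proof}
It is nonempty by Lemma \ref{ci} applied to $S=\emptyset$. Every connected component contains a $C$-point. By Lemma \ref{ci}, any two $C$-points lie on a complete intersection curve in $\Omega$, and such a curve is connected.
\end{proof}

Together with Corollary \ref{quotient}, this proves Theorem \ref{main1}(1).

\subsubsection{Lefschetz theorems}
For a closed subset $S\subset Y_C$, we write $\wh Y_S$ for the formal completion of $Y_C$ along $S$. A complete intersection $S$ of positive dimension meets every nonzero effective divisor. Hence every Zariski open neighborhood $j:U\hookrightarrow Y_C$ of $S$ has a complement of codimension at least $2$. If $\se$ is a vector bundle on $U$, it follows that $j_*\se$ is coherent, and that $H^0(U,\se)$ is finite-dimensional and does not change when $U$ is shrunk around $S$. With this in mind, the Lefschetz theorems read as follows.

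\begin{theorem}{\rm (Grothendieck \cite{SGA2}; see \cite[Ch.~IV, \S1]{Har})}\label{lefschetz}
Let $S$ be a complete intersection in the smooth projective variety $Y_C$.
\begin{enumerate}
\item If $\dim S\geq1$, then, for every vector bundle $\se$ on a Zariski open $U\supset S$, the map $H^0(U,\se)\to H^0(\wh Y_S,\se)$ is an isomorphism.
\item If $\dim S\geq2$, then every vector bundle on $\wh Y_S$ is the completion of a vector bundle on some Zariski open $U\supset S$.
\end{enumerate}
\end{theorem}

\subsection{Formal sections}
Let $E$ be a vector bundle on $\Omega_C$, and let $S$ be a closed subset lying in $\Omega$. The infinitesimal neighborhoods $S_n$ of $S$ are projective schemes, and $S_n^{\an}\subset\Omega_C$. By GAGA, the restrictions of $E$ to the $S_n^{\an}$ define a vector bundle $\wh E_S$ on $\wh Y_S$. We set
\[
V_S(E):=\varprojlim_nH^0(S_n^{\an},E)=H^0(\wh Y_S,\wh E_S).
\]
An inclusion $S\subset S'$ induces a restriction map $V_{S'}(E)\to V_S(E)$.

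\begin{definition}
Let $\scc$ be the set of supports of complete intersection curves lying in $\Omega$, ordered by inclusion. We set
\[
V(E):=\varprojlim_{S\in\scc}V_S(E).
\]
\end{definition}

By Lemma \ref{ci}, the set $\scc$ is nonempty and directed. It is stable under $G(K)$, because $\Omega$ is.

\begin{proposition}\label{formal}
Let $E$ be a vector bundle of rank $r\geq1$ on $\Omega_C$.
\begin{enumerate}
\item For every $S\in\scc$, the projection $V(E)\to V_S(E)$ is an isomorphism of finite-dimensional $C$-vector spaces.
\item For $m\gg0$, the dimension of $V(E(m))$ is a polynomial in $m$ with leading term $8640\,r\,m^6/6!$.
\item Let $H\to G(K)$ be a group homomorphism. If $E$ is $H$-equivariant, then $H$ acts linearly on $V(E)$. An element of the kernel that acts on $E$ by a scalar acts on $V(E)$ by the same scalar.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $S\subset S'$ be elements of $\scc$. By Lemma \ref{ci}, there is a complete intersection surface $\Sigma\supset S'$ lying in $\Omega$. By Theorem \ref{lefschetz}(2), $\wh E_\Sigma$ is the completion of a vector bundle $\se$ of rank $r$ on a Zariski open neighborhood $j:U\hookrightarrow Y_C$ of $\Sigma$. Then $\wh E_S$ and $\wh E_{S'}$ are the completions of $\se$ along $S$ and $S'$. Consider the maps
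\[
H^0(U,\se)\to V_{S'}(E)\to V_S(E).
\]
The first map and the composition are isomorphisms, by Theorem \ref{lefschetz}(1). Hence all transition maps of the system are isomorphisms of finite-dimensional spaces. Since $\scc$ is directed, this proves (1).

The same argument gives $V(E(m))\simeq H^0(Y_C,(j_*\se)(m))$ for all $m$. The coherent sheaf $j_*\se$ has generic rank $r$, so (2) follows from \eqref{degree}.

For (3), let $h\in H$ have image $g\in G(K)$. It induces isomorphisms $V_S(E)\to V_{gS}(E)$ that are compatible with the restriction maps and with the group law. As $g$ permutes $\scc$, they define an action on the limit. The last assertion is clear from this description.
\end{proof}

\subsection{Azumaya algebras}
Fix a torsion-free cocompact lattice $\Gamma$, an extension \eqref{ext} and a character $\chi$. Let $X=\Gamma\backslash\Omega$. The following lemma is the usual dictionary between Azumaya algebras and twisted vector bundles (see \cite[Ch.~V, \S4]{Gir}, \cite{dJ}).

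\begin{lemma}\label{twisted}
The class $\alpha_\chi$ is represented by an Azumaya algebra of degree $r$ on $X_C$ if and only if there is a $\wt\Gamma$-equivariant vector bundle of rank $r$ on $\Omega_C$ on which $\mu$ acts through $\chi$.
\end{lemma}

\begin{proof}
The quotient stack $[\Omega_C/\wt\Gamma]$ is a $\mu$-gerbe over $X_C$, and its class is the image of the class of \eqref{ext}. The class of an Azumaya algebra $\sa$ is that of the $\Gm$-gerbe of its splittings, i.e., of vector bundles $E$ together with an isomorphism $\mathscr{E}nd(E)\simeq\sa$. Thus $\sa$ represents $\alpha_\chi$ exactly when there is a morphism from the first gerbe to the second that induces $\chi$ on the bands. Such a morphism is a $\wt\Gamma$-equivariant splitting $E$ of $\sa$ over $\Omega_C$ on which $\mu$ acts through $\chi$. Conversely, given an equivariant bundle $E$ as in the statement, $\mu$ acts trivially on $\mathscr{E}nd(E)$, which therefore descends to an Azumaya algebra on $X_C$ with such a splitting. (The opposite sign convention replaces $E$ by its dual and does not affect the statement.)
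\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}{\rm(2)} and {\rm(3)}]
If $M$ is a $\chi$-representation, we apply Lemma \ref{twisted} to $M\otimes_C\so_{\Omega_C}$. It shows that $\alpha_\chi$ is represented by an Azumaya algebra of degree $\dim M$. This gives the ``if'' part of (2) and the first divisibility in (3).

Conversely, suppose that $\alpha_\chi$ is represented by an Azumaya algebra of degree $r$, and let $E$ be given by Lemma \ref{twisted}. Since $\so(1)$ is $G$-linearized, each $E(m)$ is again $\wt\Gamma$-equivariant, with $\mu$ acting through $\chi$. By Proposition \ref{formal}, $V(E(m))$ is a $\chi$-representation for $m\gg0$. This finishes the proof of (2). Taking the sixth difference of the polynomial in Proposition \ref{formal}(2), we get, for $m\gg0$,
\[
8640\,r=\sum_{i=0}^6(-1)^i\binom6i\dim V(E(m+i)).
\]
Hence $D\mid8640\,r$. Taking the greatest common divisor over all $r$ finishes the proof of (3).
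\end{proof}

\subsection{Ideal sheaves}

\begin{proof}[Proof of Theorem \ref{main1}{\rm(4)}]
The pairs formed by a line and a Lagrangian plane not containing it make up a dense open orbit of $G_C$ in $Y_C$. Choose $y\in\Omega(C)$ in this orbit, and let $x$ be its image in $X(C)$. By the Borel density theorem \cite[Ch.~II, \S4]{Mar}, $\Gamma$ is Zariski dense in $G$. So $\Gamma y$ is Zariski dense in $Y_C$.

A map from a vector bundle to $\si_x$ gives a section $s$ of a vector bundle $E$ on $\Omega_C$ that vanishes on $\Gamma y$. We have to show that $s=0$. Choose a complete intersection surface $\Sigma$ lying in $\Omega$. By Theorem \ref{lefschetz}, the completion of $(E,s)$ along $\Sigma$ comes from a pair $(\se,\sigma)$ on a Zariski open $U\supset\Sigma$.

Let $y'\in\Gamma y\cap U$. By Lemma \ref{ci}, there is a complete intersection surface $\Sigma'\supset\Sigma\cup\{y'\}$ lying in $\Omega$. It gives in the same way a pair $(\se',\sigma')$ on some $U'\supset\Sigma'$, and $\sigma'(y')=0$. The two pairs have isomorphic completions along $\Sigma$. By Theorem \ref{lefschetz}(1), completion along $\Sigma$ is fully faithful on vector bundles over $U\cap U'$. So the two pairs are isomorphic over $U\cap U'$, and $\sigma(y')=0$.

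Since $\Gamma y\cap U$ is Zariski dense, $\sigma=0$. Hence $s$ vanishes to infinite order along $\Sigma$. As $\Omega_C$ is smooth and connected, $s=0$.
\end{proof}

\section{Arithmetic lattices}

In this section we construct lattices in $G(K)$ with two kinds of central extensions. Those of the first kind have no $\chi$-representations, and those of the second kind have only large ones.

\subsection{The congruence subgroup property}
By weak approximation and Krasner's lemma, there is a totally real number field $F$ with a place $v$ such that $F_v\simeq K$. Choose a diagonal quadratic form in five variables over $F$ whose coefficients are totally positive and are close, at $v$, to $(1,-1,1,-1,1)$. Let $\GG$ be its spin group. It is absolutely almost simple and simply connected of type $B_2$, the group $\GG(F\otimes\R)$ is compact, and $\GG_K\simeq G$.

Let $\A_f$ be the ring of finite ad\`eles of $F$, and let $\A_f^v$ be the ring of finite ad\`eles away from $v$. For a compact open subgroup $U\subset\GG(\A_f^v)$, we set
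\[
\Gamma_U:=\GG(F)\cap U\subset G(K).
\]
This is a finitely generated cocompact lattice \cite[Ch.~5]{PlR}. It is torsion-free as soon as the projection of $U$ to one local factor is torsion-free. By strong approximation \cite[Ch.~7]{PlR}, $\GG(F)$ is dense in $\GG(\A_f^v)$, so $\Gamma_U$ is dense in $U$.

For a locally compact group $H$, we write $H^2(H)$ for the group of topological central extensions of $H$ by $\R/\Z$. We regard $\GG(F)$ as a discrete group. We will use the following known results.

\begin{theorem}\label{inputs}
\begin{enumerate}
\item {\rm (Moore \cite{Moo}, Matsumoto \cite{Mat})} There is a topological central extension
\[
1\to\mu(K)\to\wt G\to G(K)\to1
\]
that induces an isomorphism $\Hom(\mu(K),\R/\Z)\simeq H^2(G(K))$.
\item {\rm (Prasad--Rapinchuk \cite{PR})} The kernel of $H^2(\GG(\A_f))\to H^2(\GG(F))$ has order at most $|\mu(F)|=2$. The map $H^2(\GG(\A_f^v))\to H^2(\GG(F))$ is injective.
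\item {\rm (Rapinchuk \cite{Rap}, Tomanov \cite{Tom})} Every subgroup of finite index of $\Gamma_U$ contains $\Gamma_{U'}$ for some open subgroup $U'\subset U$.
\end{enumerate}
\end{theorem}

More precisely, the papers cited in (3), which extend Kneser's work on spin groups \cite{Kne}, show that the congruence kernel is central. This applies because $\GG$ has rank $2$ at $v$; see also \cite[\S9.5]{PlR}. Since $\GG(F)$ is perfect, the dual of the congruence kernel then embeds into the kernel of the second map in (2), which is trivial. We refer to \cite{PR2} for an account of these results.

\subsection{The metaplectic extension}
Let $\Gamma=\Gamma_U$, and let $\wt\Gamma$ be its preimage in $\wt G$. We include the proof of the next proposition since we need it for an arbitrary $K$.

\begin{proposition}{\rm (cf. Deligne \cite{Del})}\label{deligne}
Every subgroup of finite index of $\wt\Gamma$ contains the squares of $\mu(K)$.
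\end{proposition}

\begin{proof}
Let $\Delta\subset\wt\Gamma$ have finite index. Set
\[
\mu_0=\Delta\cap\mu(K),\qquad\mu=\mu(K)/\mu_0,\qquad G'=\wt G/\mu_0.
\]
We have to show that $|\mu|\leq2$. The image of $\Delta$ in $G'$ maps isomorphically onto a subgroup of finite index of $\Gamma$. By Theorem \ref{inputs}(3), the extension $G'$ therefore has a homomorphic section $s$ over some $\Gamma_{U_0}$.

Let $H\subset G'$ be the preimage of $\GG(F)$, and let $h\in H$ have image $g$. The sections $s$ and $\gamma\mapsto h\,s(g^{-1}\gamma g)\,h^{-1}$ are both defined on $\Gamma_{U_0\cap gU_0g^{-1}}$. They differ there by a homomorphism to $\mu$, so they agree on some $\Gamma_{U'}$, again by Theorem \ref{inputs}(3). It follows that the subgroups $s(\Gamma_{U'})$, for $U'\subset U_0$ open, are a basis of neighborhoods of $1$ for a group topology on $H$. The completion $\wh H$ contains $U_0$ as a compact open subgroup. By strong approximation, it is a topological central extension
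\[
1\to\mu\to\wh H\to\GG(\A_f^v)\to1.
\]

Now consider the quotient of $G'\times\wh H$ by the diagonal copy of $\mu$. It is a topological central extension of $\GG(\A_f)$ by $\mu$, and its restriction to $G(K)$ is $G'$. The diagonal map from $H$ splits it over $\GG(F)$. Push it out along an injective character $\psi:\mu\to\R/\Z$. By Theorem \ref{inputs}(2), the resulting class is killed by $2$. By Theorem \ref{inputs}(1), its restriction to $G(K)$ has order $|\mu|$. So $|\mu|\leq2$.
\end{proof}

\begin{corollary}\label{norep}
Let $\chi:\mu(K)\to C^\times$ be a character. If $\wt\Gamma$ has a $\chi$-representation, then $\chi^2=1$.
\end{corollary}

\begin{proof}
The image of $\wt\Gamma$ in such a representation is a finitely generated linear group. It is residually finite by Malcev's theorem. By Proposition \ref{deligne}, the squares of $\mu(K)$ act trivially.
\end{proof}

\subsection{Heisenberg extensions}\label{heisenberg}
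Fix a prime $\ell$ and an integer $m\geq1$. Choose distinct finite places $w_0,w_1,\dots,w_m$ of $F$, different from $v$, such that, for $i\geq1$, the group $\GG$ is split at $w_i$ and the residue field $k_i$ has cardinality congruent to $1$ modulo $\ell$. We take $U=\prod_{w\neq v}U_w$ with $U_{w_0}$ torsion-free and with $U_{w_i}\subset\Sp_4(\so_{F_{w_i}})$, for $i\geq1$, equal to the preimage of the diagonal torus $(k_i^\times)^2$. Then $\Gamma=\Gamma_U$ is torsion-free, and we have surjections
\[
U\to A:=\prod_{i=1}^m(k_i^\times)^2\to A/A^\ell\simeq(\Z/\ell)^m\times(\Z/\ell)^m.
\]
The first one has a homomorphic section, given by Teichm\"uller lifts.

Let $\mu\subset C^\times$ be generated by a primitive $\ell$-th root of unity $\zeta$, and let $\chi$ be the inclusion. The cocycle $((a,b),(a',b'))\mapsto\zeta^{a\cdot b'}$ defines the Heisenberg extension of $A/A^\ell$ by $\mu$. Its commutator pairing is nondegenerate. We write $\wt A$, $\wt U$ and $\wt\Gamma$ for its pullbacks to $A$, $U$ and $\Gamma$.

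\begin{proposition}\label{large}
The greatest common divisor of the dimensions of the $\chi$-representations of $\wt\Gamma$ is $\ell^m$.
\end{proposition}

\begin{proof}
Over an algebraically closed field of characteristic different from $\ell$, a twisted group algebra of $(\Z/\ell)^{2m}$ with nondegenerate commutator pairing is a matrix algebra of size $\ell^m$. In particular there is a $\chi$-representation of dimension $\ell^m$.

Let $M$ be any $\chi$-representation. As $\wt\Gamma$ is finitely generated, $M$ is defined over a finitely generated subring of $C$ containing $1/\ell$. Reducing modulo a maximal ideal, we get a representation $\overline M$ of the same dimension over a finite field $k$ of characteristic different from $\ell$, on which $\mu$ acts through a faithful character.

The extension $\wt U$ has a canonical section $s$ over the kernel of $U\to A$. By Theorem \ref{inputs}(3), there is an open normal subgroup $U'$ of $U$, contained in this kernel, such that $s(\Gamma_{U'})$ acts trivially on $\overline M$. Since $\Gamma$ is dense in $U$, we have
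\[
\wt\Gamma/s(\Gamma_{U'})\simeq\wt U/s(U').
\]
The Teichm\"uller section embeds $\wt A$ into this group. So $\overline M$ is a representation of $\wt A$.

The preimage of $A^\ell$ in $\wt A$ is central. It acts by scalars on each irreducible subquotient of $\overline M\otimes_k\bar k$. Such a subquotient is therefore a module over a twisted group algebra of $A/A^\ell$ with nondegenerate commutator pairing, and it has dimension $\ell^m$. Hence $\ell^m$ divides $\dim M$.
\end{proof}

\section{Brauer groups of the quotients}

It remains to combine Theorem \ref{main1} with the results of the previous section.

\subsection{Proof of Corollary \ref{main2}}
Assume first that $d=6$.

\vskip.2cm
(i) \emph{Grothendieck's question.} Let $\Gamma=\Gamma_U$ be torsion-free, let $X=\Gamma\backslash\Omega$, and let $\wt\Gamma$ be the preimage of $\Gamma$ in $\wt G$. The inclusion $\iota:\mu(K)\hookrightarrow K^\times$ defines a class $\alpha=\alpha_\iota\in\Br'(X)$, which is killed by $N$. We have $m\alpha=\alpha_{\iota^m}$. If $m\alpha_C$ lies in $\Br(X_C)$, then $\wt\Gamma$ has an $\iota^m$-representation, by Theorem \ref{main1}(2). Corollary \ref{norep} gives $\iota^{2m}=1$, that is, $N\mid2m$.

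\vskip.2cm
(ii) \emph{Period and index.} Take $\Gamma$, $\wt\Gamma$ and $\chi$ as in Section \ref{heisenberg}, and let $\beta=\alpha_\chi$. Then $\ell\beta=0$. By Theorem \ref{main1} and Proposition \ref{large}, the class $\beta$ lies in $\Br(X_C)$ and
\begin{equation}\label{index}
\ind(\beta)\mid\ell^m,\qquad\ell^m\mid8640\cdot\ind(\beta).
\end{equation}
Since $8640=2^6\cdot3^3\cdot5$, we get $\ind(\beta)\geq\ell^{m-6}$. For $m>6$ this implies $\beta\neq0$, so $\per(\beta)=\ell$. It now suffices to take $m$ large.

\vskip.2cm
(iii) \emph{Resolution property.} By Theorem \ref{main1}(4), the nonzero sheaf $\si_x$ is not a quotient of a vector bundle.

\vskip.2cm
For $d>6$, we pull back the classes and the sheaf to $X\times\PP^{d-6}$. The projection to $X$ has a section, along which Azumaya algebras and surjections from vector bundles can be restricted. So all three statements persist. \qed

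\subsection{Examples}

\begin{example}\label{examples}
\begin{enumerate}
\item Let $K=\Q_p$ with $p\geq5$. We can take $F=\Q$, and $N=p-1$. We get a smooth proper sixfold $X$ over $\Q_p$ and a class whose image in $\Br'(X_C)/\Br(X_C)$ has order $p-1$ or $(p-1)/2$.
\item Let $p$ and $n$ be arbitrary, and let $K=\Q_p(\mu_{2n})$. The image of $\alpha_C$ in $\Br'(X_C)/\Br(X_C)$ has order $N$ or $N/2$, which is a multiple of $n$. So this quotient contains $\Z/n$. In particular, non-representable classes occur both with order prime to $p$ and with order a power of $p$.
\item Let $\ell\geq7$ be a prime and let $m\geq1$. By \eqref{index}, the class $\beta$ has period $\ell$ and index exactly $\ell^m$, on a smooth proper variety of dimension $6$.
\end{enumerate}
\end{example}

\end{document}
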